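\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\df}{\colon}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\rH}{{\mathrm H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\vpi}{\varpi}
\newcommand{\LL}{\Lambda}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\rad}{\operatorname{rad}}
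\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Du}{\operatorname{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wti}{\widetilde}

\begin{document}

\title[Generalized preprojective algebras and cluster algebras]
{Generalized preprojective algebras categorify the cluster algebras of unipotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the generalized preprojective algebras $\Pi(C,D)$ of Gei{\ss}, Leclerc and Schr\"oer categorify the cluster algebras attached to the elements of the Weyl group, for every symmetrizable Cartan matrix $C$ and every symmetrizer $D$. The mutation of maximal rigid locally free modules follows the Fomin-Zelevinsky rule for skew-symmetrizable matrices. As a consequence, all cluster monomials belong to the dual semicanonical basis, in every symmetrizable type. The proof lifts rigid modules to a power series ring, where their endomorphism algebras become orders of finite global dimension.
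\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\numberwithin{equation}{section}
\tableofcontents
\parskip2mm

\section{Introduction and main results}\label{sec1}

\subsection{Preprojective algebras and cluster algebras}\label{intro:1}
Let $N$ be the maximal pro-unipotent subgroup of a symmetric Kac-Moody group, and let $w$ be an element of the Weyl group. Gei{\ss}, Leclerc and Schr\"oer \cite{GLS1,GLS2,GLS3} and Buan, Iyama, Reiten and Scott \cite{BIRS} studied a category $\cC_w$ of modules over the corresponding preprojective algebra. Their work gives the following picture.
\begin{itemize}
\item[(1)] $\cC_w$ is a stably $2$-Calabi-Yau Frobenius category, and its basic maximal rigid modules have $\ell(w)$ indecomposable summands.
\item[(2)] The mutation of maximal rigid modules follows the Fomin-Zelevinsky rule.
\item[(3)] The rigid modules reachable by mutation correspond to the cluster monomials in the coordinate ring of the unipotent subgroup $N(w)$.
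\item[(4)] These cluster monomials belong to the dual of Lusztig's semicanonical basis \cite{Lu}.
\end{itemize}
In \cite{GLS4}, Gei{\ss}, Leclerc and Schr\"oer attached a generalized preprojective algebra $\Pi(C,D)$ to any symmetrizable Cartan matrix $C$ with symmetrizer $D$. As explained in the introduction of \cite{G}, the purpose of the series beginning with \cite{GLS4} is to carry this picture over to the symmetrizable case. We prove (1)--(4) for $\Pi(C,D)$, without any assumption on $C$, $D$ or $w$. The semicanonical basis in (4) is the one recently constructed by Fei \cite{F2}.

The classical proof of (2) rests on the fact that the endomorphism algebra of a maximal rigid module has finite global dimension. This excludes loops and $2$-cycles from its quiver. For $\Pi(C,D)$ loops do occur, and the global dimension is infinite in general. We recover a finite global dimension by deforming the nilpotency relations.

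\subsection{Definition of $\Pi$, $\wh\Pi$ and $\cC_w$}\label{intro:2}
Let $K$ be an algebraically closed field. Let $C=(c_{ij})\in M_n(\Z)$ be a symmetrizable generalized Cartan matrix, and let $D=\operatorname{diag}(c_1,\ldots,c_n)$ be a symmetrizer, so that $c_i\ge1$ and $DC$ is symmetric. For $c_{ij}<0$ put
\[
g_{ij}:=|\gcd(c_{ij},c_{ji})|,\qquad f_{ij}:=|c_{ij}|/g_{ij},\qquad k_{ij}:=\gcd(c_i,c_j).
\]
Then $c_i=k_{ij}f_{ji}$. The quiver $\ov Q$ has vertices $1,\ldots,n$, a loop $\vep_i$ at each vertex, and $g_{ij}$ arrows $j\to i$ whenever $c_{ij}<0$. From now on the letter $a$ in a sum denotes an arrow which is not a loop. These arrows come in pairs $a\df j\to i$ and $a^*\df i\to j$, and an orientation of $C$ provides signs with $\sgn(a^*)=-\sgn(a)$.

Let $R:=K[[t]]$ and $F:=K((t))$. Let $\wh\Pi$ be the quotient of $R\ov Q$ by the relations
\[
\vep_i^{c_i}=te_i,\qquad
\vep_i^{f_{ji}}a=a\vep_j^{f_{ij}}\quad(a\df j\to i),\qquad
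\sum_{a\df j\to i}\ \sum_{f=0}^{f_{ji}-1}\sgn(a)\,\vep_i^faa^*\vep_i^{f_{ji}-1-f}=0.
\]
Then $\Pi:=\wh\Pi/t\wh\Pi$ is the algebra $\Pi(C,D)$ of \cite{GLS4}. Put $H_i:=K[\vep_i]/(\vep_i^{c_i})$. A finite-dimensional $\Pi$-module $M$ is \emph{locally free} if each $M_i:=e_iM$ is free over $H_i$. Let $E_i$ be the module $H_i$ placed at the vertex $i$. A module is \emph{$E$-filtered} if it has a finite filtration with factors among the $E_i$.

A \emph{lattice} is a $\wh\Pi$-module $\wh M$ which is free of finite rank over $R$. Its \emph{reduction} $M=\wh M/t\wh M$ is locally free, and we call $\wh M$ a \emph{lift} of $M$.

Put $I_i:=\Pi(1-e_i)\Pi$. Let $\bi=(i_1,\ldots,i_r)$ be a reduced word for an element $w$ of the Weyl group $W$, and put $w_k:=s_{i_1}\cdots s_{i_k}$. The ideal $I_w:=I_{i_1}\cdots I_{i_r}$ depends only on $w$. Let $\Pi_w:=\Pi/I_w$, and let $\cC_w$ be the category of locally free $\Pi$-modules which embed into a free $\Pi_w$-module of finite rank. Define
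\[
V_k:=\Pi_{w_k}e_{i_k},\qquad V_\bi:=V_1\oplus\cdots\oplus V_r.
\]
Let $k^-$ and $k^+$ be the positions of the previous and of the next occurrence of the letter $i_k$ in $\bi$. If there is none, put $k^-=0$ and $k^+=r+1$, respectively. The standard exchange matrix $\wti B_\bi=(b_{lk})$, with $1\le l\le r$ and $k^+\le r$, is given by
\[
b_{lk}:=\begin{cases}
1&\text{if $l=k^-$},\\
-1&\text{if $l=k^+$},\\
c_{i_li_k}&\text{if $l<k<l^+<k^+$},\\
-c_{i_li_k}&\text{if $k<l<k^+<l^+$},\\
0&\text{otherwise}.
\end{cases}
\]

\subsection{Main results}\label{intro:3}
A module $T\in\cC_w$ is \emph{rigid} if $\Ext^1_\Pi(T,T)=0$. A rigid module $T$ is \emph{maximal rigid} if each $X\in\cC_w$ with $T\oplus X$ rigid lies in $\add(T)$.

\begin{Thm}\label{thm:main1}
The category $\cC_w$ is a stably $2$-Calabi-Yau Frobenius category with projective-injective objects $\add(\Pi_w)$. Furthermore, the following hold:
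\begin{itemize}
\item[(i)] Each rigid module $X\in\cC_w$ is $E$-filtered and has a lift $\wh X$, which is unique up to isomorphism.
\item[(ii)] A basic rigid module in $\cC_w$ has at most $r=\ell(w)$ indecomposable summands, with equality if and only if it is maximal rigid. The module $V_\bi$ is basic and maximal rigid.
\item[(iii)] Let $T=T_1\oplus\cdots\oplus T_r$ be basic and maximal rigid. Then $\End_{\wh\Pi}(\wh T)$ has finite global dimension. The quotient of $\End_\Pi(T_j)$ by the maps factoring through $\add(T/T_j)$ is isomorphic to $K[\vep]/(\vep^{d_j})$, where $d_j\ge1$ depends only on $T_j$.
\end{itemize}
\end{Thm}

\begin{Thm}\label{thm:main2}
Let $T=T_1\oplus\cdots\oplus T_r$ be basic and maximal rigid in $\cC_w$, and suppose that $T_k\notin\add(\Pi_w)$. The following hold:
\begin{itemize}
\item[(i)] Up to isomorphism there is a unique indecomposable module $T_k^*\not\cong T_k$ in $\cC_w$ such that $\mu_k(T):=T/T_k\oplus T_k^*$ is basic and maximal rigid. There are non-split exact sequences
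\begin{equation}\label{eq:exchange}
0\to T_k\to T'\to T_k^*\to0\qquad\text{and}\qquad0\to T_k^*\to T''\to T_k\to0
\end{equation}
given by minimal $\add(T/T_k)$-approximations, and $\dim\Ext^1_\Pi(T_k^*,T_k)=d_k$.
\item[(ii)] The modules $T'$ and $T''$ have no common indecomposable summand.
\item[(iii)] Let $\wti B_T=(b_{jk})$, where $b_{jk}$ is the multiplicity of $T_j$ in $T'$ minus its multiplicity in $T''$. Then $d_jb_{jk}=-d_kb_{kj}$ whenever both sides are defined, and
\[
\wti B_{\mu_k(T)}=\mu_k(\wti B_T).
\]
\item[(iv)] For $T=V_\bi$ we have $\wti B_T=\wti B_\bi$ and $d_k=c_{i_k}$.
\end{itemize}
\end{Thm}

Now let $K=\C$. Let $\n$ be the positive part of the Kac-Moody algebra of $C$, and identify $\C[N]$ with the graded dual of $U(\n)$. Let $\Delta_k\in\C[N]$ be the unipotent minor attached to $w_k$ and the fundamental weight $\vpi_{i_k}$, see Section~\ref{sec:7.3}. Let $\mathcal A(w)$ be the cluster algebra with initial seed $((\Delta_1,\ldots,\Delta_r),\wti B_\bi)$. It is known to be the coordinate ring of $N(w)$, see \cite{GY}; our proofs do not use this fact.

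Fei \cite{F2} attaches a function $\vph_M\in\C[N]$ to each nilpotent module $M$ over $F\otimes_R\wh\Pi$. He also constructs the \emph{dual semicanonical basis} $\{\rho_Z\}$ of $\C[N]$. It is indexed by the components $Z$ of maximal dimension, in the sense of \cite{GLS5}, of the varieties of $E$-filtered $\Pi$-modules. We recall this in Section~\ref{sec:7.1}. For a rigid module $X\in\cC_w$ we put $\vph_X:=\vph_{F\otimes\wh X}$. We call $X$ \emph{reachable} if $X\in\add(T)$ for some $T$ obtained from $V_\bi$ by a sequence of mutations.

\begin{Thm}\label{thm:main3}
For $K=\C$ the following hold:
\begin{itemize}
\item[(i)] For each rigid $X\in\cC_w$, the closure $Z$ of the orbit of $X$ is a maximal component, and $\vph_X=\rho_Z$.
\item[(ii)] We have $\vph_{V_k}=\Delta_k$. In the situation of Theorem~\ref{thm:main2} we have
\[
\vph_{T_k}\vph_{T_k^*}=\vph_{T'}+\vph_{T''}.
\]
\item[(iii)] The map $X\mapsto\vph_X$ is a bijection between the isomorphism classes of reachable rigid modules in $\cC_w$ and the cluster monomials of $\mathcal A(w)$.
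\end{itemize}
In particular, every cluster monomial belongs to the dual semicanonical basis.
\end{Thm}

\begin{Cor}\label{cor:dynkin}
If $C$ is of Dynkin type and $w_0$ is the longest element of $W$, then $\cC_{w_0}$ consists of all locally free $\Pi$-modules. Thus the three theorems above apply to all locally free rigid $\Pi$-modules.
\end{Cor}

We point out two limitations. First, we do not prove that every rigid module in $\cC_w$ is reachable; to our knowledge this is open already for classical preprojective algebras. Theorems~\ref{thm:main1}, \ref{thm:main2} and \ref{thm:main3}(i),(ii) do not assume reachability. Second, $\vph_X$ is determined by $X$, but it is computed on the lift of $X$. Euler characteristics of locally free flags in $X$ itself cannot be used in general, since \cite{F2} contains a rigid module on which they violate a Serre relation.

\subsection{Previous work}
\subsubsection{}
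Demonet \cite{D} categorified cluster algebras of symmetrizable unipotent groups by equivariant modules over the classical preprojective algebra of an unfolded quiver. This produces the cluster monomials, but neither a basis containing them nor a statement about $\Pi(C,D)$. Such a basis is the subject of \cite{F2}, on which we rely in Section~\ref{sec7} only. Fei \cite{F1} also develops a mutation theory for species with potentials over $\C((t))$.

\subsubsection{}
The ideals $I_w$ of $\Pi$ were studied by Fu and Geng \cite{FG}, and their layers by Murakami \cite{Mu}. Section~\ref{sec:3.1} gives short proofs of the facts we need from this theory. The approximation and tilting arguments follow \cite{GLS1,BIRS}, see also \cite{ZZ}. Buan, Marsh and Vatne \cite{BMV} observed that loops are no obstacle to matrix mutation as long as there are no $2$-cycles.

\subsubsection{}
Lifting to power series was used in \cite{GLS6} for the algebras $H(C,D,\Omega)$, where it is unobstructed. For $\Pi$ the obstruction space of a non-zero module is never zero. Our tools are Eisenbud's periodic resolutions \cite{E} and Lenzing's trace method \cite{Le,I}. The latter is behind the exclusion of $2$-cycles in \cite{GLS1}. The additional point here is that, for an order, traces also detect integral elements, see Pro\-po\-si\-tion~\ref{prop:dvr}.

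\subsection{}
Section~\ref{sec2} deals with homomorphisms and extensions of modules and lattices. In Section~\ref{sec3} we study $\cC_w$ and $V_\bi$ and prove Corollary~\ref{cor:dynkin}. Section~\ref{sec4} contains three general results on orders. They are applied in Sections~\ref{sec5} and~\ref{sec6} to prove Theorems~\ref{thm:main1} and~\ref{thm:main2}. Theorem~\ref{thm:main3} is proved in Section~\ref{sec7}, and Section~\ref{sec8} works out an example.

\subsection{Notation}
Let $\alpha_i$ be the simple roots and $\vpi_i$ the fundamental weights. We use a $W$-invariant symmetric form with $(\alpha_i,\alpha_j)=c_ic_{ij}$ and $(\vpi_i,\alpha_j)=c_i\delta_{ij}$. For any finite-dimensional module $M$ put $\rk M:=\sum_i(\dim M_i/c_i)\alpha_i$, so that $\dim M_i=(\vpi_i,\rk M)$. By $\Du$ we denote the duality over the base field. We omit the algebra from $\Hom$ and $\Ext$ when it is $\Pi$ or $\wh\Pi$. For an $R$-module $X$ we write $X_F:=F\otimes_RX$.

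\section{Homomorphisms, extensions and lifts}\label{sec2}

\subsection{A self-dual complex}\label{sec:2.1}
Let $L$ be either $R$ or a field which is an $R$-algebra. In this subsection we consider modules over $L\otimes_R\wh\Pi$, and we write
\[
H_i=L[\vep_i]/(\vep_i^{c_i}-t),\qquad H_{ij}=L[z]/(z^{k_{ij}}-t).
\]
We embed $H_{ij}$ into $H_i$ by $z\mapsto\vep_i^{f_{ji}}$, and into $H_j$ by $z\mapsto\vep_j^{f_{ij}}$. Then the arrows $j\to i$ act by $H_{ij}$-linear maps. If $u$ is an $H_{ij}$-linear map between $H_i$-modules, then
\[
\pi_{ij}(u):=\sum_{f=0}^{f_{ji}-1}\vep_i^fu\vep_i^{f_{ji}-1-f}
\]
is $H_i$-linear. For modules $M$ and $N$ let $\sC^\bullet(M,N)$ be the complex
\[
\bigoplus_i\Hom_{H_i}(M_i,N_i)\xrightarrow{d^0}\bigoplus_{a\df j\to i}\Hom_{H_{ij}}(M_j,N_i)\xrightarrow{d^1}\bigoplus_i\Hom_{H_i}(M_i,N_i),
\]
where
\[
d^0(f)_a=N(a)f_j-f_iM(a),\qquad
d^1(x)_i=\sum_{a\df j\to i}\sgn(a)\,\pi_{ij}\bigl(N(a)x_{a^*}+x_aM(a^*)\bigr).
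\]
We have $\rH^0=\Hom(M,N)$, and $\rH^1$ classifies the extensions of $M$ by $N$ which split over $\prod_iH_i$. Hence $\rH^1=\Ext^1(M,N)$ if $M$ is locally free. When $L$ is a field, the $H_i$ are selfinjective, and the same holds if $N$ is locally free.

The next lemma is a slight extension of the Ext-symmetry in \cite[Section~12]{GLS4}.

\begin{Lem}\label{lem:dual}
Let $L$ be a field, let $M$ and $N$ be finite-dimensional, and let $M$ be locally free. There are perfect pairings between $\sC^p(M,N)$ and $\sC^{2-p}(N,M)$ under which the differentials are adjoint up to sign. Consequently
\[
\Ext^1(M,N)\cong\Du\Ext^1(N,M),\qquad\rH^2(\sC^\bullet(M,N))\cong\Du\Hom(N,M),
\]
functorially, and
\begin{equation}\label{eq:CB}
\dim\Ext^1(M,N)=\dim\Hom(M,N)+\dim\Hom(N,M)-(\rk M,\rk N).
\end{equation}
\end{Lem}

\begin{proof}
For an endomorphism $u$ of a free $H_i$-module, let $\tr_i(u)$ be the coefficient of $\vep_i^{c_i-1}$ in its trace. Define $\tr_{ij}$ in the same way, using $H_{ij}$ and $z^{k_{ij}-1}$. The algebras $H_i$ and $H_{ij}$ are symmetric for these linear forms. So the pairings $\sum_i\tr_i(g_if_i)$ in degrees $0$ and $2$, and $\sum_a\sgn(a)\tr_{ij}(y_{a^*}x_a)$ in degree $1$, are perfect. Here all traces are taken on $M$.

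Let $\lambda\df H_i\to H_{ij}$ be the coefficient of $\vep_i^{f_{ji}-1}$. The bases $(\vep_i^f)$ and $(\vep_i^{f_{ji}-1-f})$ are dual with respect to $\lambda$. Thus the map $u\df v\mapsto p\lambda(qv)$ on $H_i$ has trace $\lambda(pq)$ over $H_{ij}$, and $\pi_{ij}(u)$ is multiplication by $pq$. It follows that $\tr_i(\pi_{ij}(u))=\tr_{ij}(u)$ for each $H_{ij}$-linear endomorphism $u$ of $M_i$. For $x\in\sC^1(M,N)$ and $g\in\sC^0(N,M)$ we get
\[
\sum_i\tr_i(g_i\,d^1(x)_i)=\sum_{a\df j\to i}\sgn(a)\tr_{ij}\bigl((M(a^*)g_i-g_jN(a^*))x_a\bigr),
\]
which is the pairing of $x$ with $d^0(g)$. The other adjunction is checked in the same way. Finally, the Euler characteristic of $\sC^\bullet(M,N)$ is $(\rk M,\rk N)$.
\end{proof}

\subsection{Lifts}
If $\wh M$ is a lattice, then $\wh M_i$ is free over $K[[\vep_i]]$. For two lattices, $\sC^\bullet(\wh M,\wh N)$ is therefore a complex of free $R$-modules of finite rank, and its formation commutes with base change. The lift of $E_i$ is $\wh E_i:=K[[\vep_i]]$.

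\begin{Lem}\label{lem:lift}
Let $\wh M$ and $\wh N$ be lattices with reductions $M$ and $N$. The following hold:
\begin{itemize}
\item[(i)] If $\Ext^1(M,N)=0$, then $\Ext^1(\wh M,\wh N)=0$, and $\Hom(M,N)$ is the reduction of $\Hom(\wh M,\wh N)$.
\item[(ii)] If $\Hom(N,M)=0$, then each extension $0\to N\to Y\to M\to0$ is the reduction of an extension of $\wh M$ by $\wh N$.
\item[(iii)] A rigid module has at most one lift, up to isomorphism.
\end{itemize}
\end{Lem}

\begin{proof}
Write $\wh\rH^p$ and $\rH^p$ for the cohomology of $\sC^\bullet(\wh M,\wh N)$ and of its reduction. There are exact sequences
\[
0\to\wh\rH^p/t\wh\rH^p\to\rH^p\to\{x\in\wh\rH^{p+1}\mid tx=0\}\to0.
\]
In (i) we get $\wh\rH^1=0$ from Nakayama's lemma, and then $\wh\rH^0/t\wh\rH^0=\rH^0$. In (ii) we have $\rH^2=0$ by Lemma~\ref{lem:dual}. Hence $\wh\rH^2=0$, and $\wh\rH^1\to\rH^1$ is onto. For (iii), use (i) to lift an isomorphism between the reductions.
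\end{proof}

If a map of lattices has injective reduction, then it is injective and its cokernel is a lattice. If it has surjective reduction, then it is surjective. In both cases we obtain a lift of the corresponding short exact sequence. We use this without further mention.

\section{The category $\cC_w$}\label{sec3}

\subsection{The ideals $I_w$}\label{sec:3.1}
Let $U\subseteq\Pi e_i$ be a submodule such that $V=\Pi e_i/U$ is finite-dimensional and locally free. For each finite-dimensional module $Y$ there is an exact sequence
\begin{equation}\label{eq:4term}
0\to\Hom(V,Y)\to e_iY\to\Hom(U,Y)\to\Ext^1(V,Y)\to0.
\end{equation}
Together with \eqref{eq:CB} it yields
\begin{equation}\label{eq:key}
\dim\Hom(U,Y)=\dim\Hom(Y,V)+(\vpi_i-\rk V,\rk Y).
\end{equation}

\begin{Prop}\label{prop:ideal}
The ideal $I_w$ does not depend on the reduced word for $w$, and the following hold:
\begin{itemize}
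\item[(i)] $\Pi_we_i$ is locally free with $\rk\Pi_we_i=\vpi_i-w\vpi_i$.
\item[(ii)] $\Hom(I_w,\Pi_w)=0$.
\item[(iii)] If $\ell(s_jw)>\ell(w)$, then $\Hom(E_j,\Pi_w)=0$ and $I_we_i/I_jI_we_i\cong E_j^b$, where $b=(w\vpi_i,\alpha_j)/c_j$.
\end{itemize}
\end{Prop}

\begin{proof}
Define $I_w$ by a fixed reduced word. Statement (i) is trivial for $w=1$, and (i) and (iii) for $w$ imply (i) for $s_jw$. So we may assume (i) and deduce the rest. Put $U=I_we_i$ and $V=\Pi_we_i$.

Take $Y=\Pi_we_l$ in \eqref{eq:key}. Since $\Hom(Y,V)=e_lV$, we get
\[
\dim\Hom(U,Y)=(\vpi_l,\vpi_i-w\vpi_i)+(w\vpi_i,\vpi_l-w\vpi_l)=0.
\]
This is (ii). For $Y=E_j$ we get
\begin{equation}\label{eq:dich}
\dim\Hom(U,E_j)=\dim\Hom(E_j,V)+(w\vpi_i,\alpha_j).
\end{equation}
At most one of these two homomorphism spaces is non-zero. Otherwise the simple top of $E_j$ would be a factor module of $U$ and a submodule of $V$, contrary to (ii).

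In the situation of (iii) we have $b\ge0$. Hence $\Hom(E_j,V)=0$ and $\dim\Hom(U,E_j)=bc_j$. Now $\sC^\bullet(V,E_j)$ is a complex of free modules over $\End(E_j)=H_j$ with $\rH^2=0$. Its $\rH^0$ is $H_j$ if $j=i$ and $i$ occurs in the word, and it is zero otherwise. So $\rH^1$ is free as well. By \eqref{eq:4term}, the $H_j$-module $\Hom(U,E_j)\cong\Du(U/I_jU)$ is free. This proves (iii).

Let $U'$ and $V'$ come from another reduced word for $w$. For $Y=V'$, formula \eqref{eq:key} gives $\dim\Hom(V',V)\ge\dim e_iV$. Thus each map $\Pi e_i\to V$ vanishes on $U'$. So $U'\subseteq U$, and $U'=U$ by symmetry.
\end{proof}

\subsection{The Frobenius structure}

\begin{Prop}\label{prop:sub}
For a finite-dimensional $\Pi$-module $Y$ the following are equivalent:
\begin{itemize}
\item[(i)] $Y$ embeds into a free $\Pi_w$-module of finite rank;
\item[(ii)] $\Hom(I_w,Y)=0$;
\item[(iii)] $I_wY=0$ and $\Ext^1(Y,\Pi_w)=0$.
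\end{itemize}
\end{Prop}

\begin{proof}
By Proposition~\ref{prop:ideal}(ii), (i) implies (ii). Clearly (ii) implies $I_wY=0$, and in that case
\[
\Hom(I_w,Y)\cong\Ext^1(\Pi_w,Y)\cong\Du\Ext^1(Y,\Pi_w).
\]
So (ii) and (iii) are equivalent.

Assume (ii) and $Y\ne0$. By \eqref{eq:key} we have $\dim\Hom(Y,\Pi_we_i)=-(\vpi_i,w^{-1}\rk Y)$, and these numbers are not all zero. Choose $f\df Y\to\Pi_w$ non-zero. By induction on the dimension, the kernel of $f$ has an embedding $g$ into some $\Pi_w^m$. The image of $f$ satisfies (i), hence (iii). So $g$ extends to $Y$, and $(f,g)$ is an embedding.
\end{proof}

\begin{Lem}\label{lem:approx}
Let $T\in\cC_w$ be rigid with $\Pi_w\in\add(T)$, and let $X\in\cC_w$. A right and a left $\add(T)$-approximation of $X$ give exact sequences
\[
0\to X'\to T^0\to X\to0\qquad\text{and}\qquad0\to X\to T^1\to X''\to0
\]
in $\cC_w$ with $\Ext^1(T,X')=0=\Ext^1(X'',T)$. If $X$ is rigid, then so are $X'$ and $X''$.
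\end{Lem}

\begin{proof}
The module $X$ is generated and cogenerated by $\Pi_w$. So the sequences are exact, and $X'$ and $X''$ are locally free. The two extension groups vanish by the approximation property. Now Proposition~\ref{prop:sub} shows that $X',X''\in\cC_w$.

Let $X$ be rigid. Then any map $X'\to X$ extends to $T^0$, and the extension factors through $T^0\to X$. So $\Hom(X',T^0)\to\Hom(X',X)$ is onto, and $\Ext^1(X',X')$ embeds into $\Ext^1(X',T^0)$. The latter is zero by Lemma~\ref{lem:dual}. The argument for $X''$ is dual.
\end{proof}

By Proposition~\ref{prop:sub}, the category $\cC_w$ is closed under extensions, and $\Pi_w$ is projective and injective in it. Lemma~\ref{lem:approx} with $T=\Pi_w$ and Lemma~\ref{lem:dual} now give the first sentence of Theorem~\ref{thm:main1}.

\begin{proof}[Proof of Corollary~\ref{cor:dynkin}]
We have $(w_0\vpi_i,\alpha_j)\le0$. By \eqref{eq:dich} and the remark following it, $\Hom(I_{w_0},E_j)=0$ for all $j$. In Dynkin type $\Pi$ is finite-dimensional \cite{GLS4}, and its simple modules are the socles of the $E_j$. Hence $I_{w_0}=0$, and Proposition~\ref{prop:sub} applies to every $Y$.
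\end{proof}

\subsection{The module $V_\bi$}\label{sec:3.3}
We have $I_je_i=\Pi e_i$ for $i\ne j$. Hence $\Pi_{w_k}$ is the direct sum of the $V_l$ with $l\le k<l^+$. With $V_0:=0$, there are exact sequences
\begin{equation}\label{eq:layer}
0\to M_k\to V_k\to V_{k^-}\to0,\qquad M_k:=I_{w_{k-1}}e_{i_k}/I_{w_k}e_{i_k}.
\end{equation}
The module $M_k$ has rank vector $\beta_k:=w_{k-1}(\alpha_{i_k})$.

For $l\le k$ the left module $I_{w_k}$ is generated by $I_{w_l}$. So $\cC_{w_l}\subseteq\cC_{w_k}$ by Proposition~\ref{prop:sub}, and
\begin{equation}\label{eq:orth}
\Ext^1(V_k,X)=0\quad(X\in\cC_{w_k}),\qquad\Hom(M_k,X)=0\quad(X\in\cC_{w_{k-1}}).
\end{equation}
In particular $V_\bi$ is a rigid module in $\cC_w$, and $V_k\notin\cC_{w_{k-1}}$. Each $V_k$ is $E$-filtered and generated by one element of $e_{i_k}V_k$, so it has a simple top. Thus $V_\bi$ is basic with $r$ indecomposable summands.

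By Proposition~\ref{prop:ideal}(iii) and Lemma~\ref{lem:lift}(ii), each $\Pi_we_i$ has a lift, which is filtered by the lattices $\wh E_j$. So we obtain a lift $\wh V=\wh V_1\oplus\cdots\oplus\wh V_r$ of $V_\bi$.

\begin{Prop}\label{prop:initial}
Let $\LL=\End(\wh V)$. Then $\LL$ has finite global dimension, and $\LL_F$ has exactly $r$ simple modules. The algebra $\End(\wh V_k)_F$ has a quotient which is a field of degree $c_{i_k}$ over $F$.
\end{Prop}

\begin{proof}
We use induction on $r$. Put $i=i_r$. Let $e\in\LL$ be the idempotent belonging to $\wh V_1\oplus\cdots\oplus\wh V_{r-1}$, and let $A=\LL/\LL e\LL$. By Lemma~\ref{lem:lift}(i) we can lift \eqref{eq:layer} for $k=r$, and we get an exact sequence of left $\LL$-modules
\[
0\to\Hom(\wh V_{r^-},\wh V)\to\Hom(\wh V_r,\wh V)\to\Hom(\wh M_r,\wh V)\to0.
\]
The first term is generated by $\LL e$. The last term is annihilated by $e$, by \eqref{eq:orth}. So the last term is $A$. Thus $A$ is non-zero, free over $R$, and of projective dimension at most $1$ over $\LL$.

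Let $v\in e_i\wh V_r$ lift the generator of $V_r=\Pi_we_i$. Evaluation at $v$ gives a map $\End(\wh V_r)\to e_i\wh V_r$, which is bijective modulo $t$, hence bijective. So there is an endomorphism $u$ with $u(v)=\vep_iv$, and it satisfies $u^{c_i}=t$. The other summands of $\Pi_w$ are among $V_1,\ldots,V_{r-1}$. Therefore $A/tA$ is a quotient of $\Pi/I_i=H_i$, and it is generated by $u$. Since $A$ is non-zero and free over $R$, we get $A\cong K[[\vep_i]]$. This gives the last statement. It also shows that $\LL_F$ has one more simple module than $e\LL_Fe$, and that all finitely generated $A$-modules have finite projective dimension over $\LL$.

Let $X$ be a finitely generated $\LL$-module. By induction $eX$ has a finite projective resolution $P_\bullet$ over $e\LL e$. The cone of $\LL e\otimes_{e\LL e}P_\bullet\to X$ is a bounded complex whose homology groups are finitely generated $A$-modules. So $X$ has finite projective dimension. In particular this holds for the finitely many simple modules, and the global dimension is finite.
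\end{proof}

\section{Orders of finite global dimension}\label{sec4}

Let $\LL$ be an $R$-algebra which is free of finite rank, with radical $\m$ and $\LL/\m\cong K^r$. Let $1=e_1+\cdots+e_r$ be a decomposition into primitive idempotents, and let $S_j$ denote the corresponding simple left or right modules. Put $\ov\LL:=\LL/t\LL$.

We call $\LL$ \emph{balanced} if it has finite global dimension and $\LL_F$ has exactly $r$ simple modules. In this case the map
\begin{equation}\label{eq:K0}
K_0(\operatorname{proj}\LL)\to K_0(\operatorname{proj}\LL_F)
\end{equation}
is bijective. Indeed, it is onto because each finitely generated $\LL_F$-module contains a $\LL$-lattice, which has a finite projective resolution, and both groups are free of rank $r$. The same argument shows that $\LL_F$ has finite global dimension.

\subsection{Syzygies without self-extensions}

\begin{Lem}\label{lem:period}
Let $\LL$ be balanced of global dimension $g$. Let $G$ be an $m$th syzygy of a finite-dimensional $\ov\LL$-module, where $m\ge g$. If $\Ext^1_{\ov\LL}(G,G)=0$, then $G$ is projective.
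\end{Lem}

\begin{proof}
Projective $\ov\LL$-modules have projective dimension at most $1$ over $\LL$. By dimension shifting the same holds for $G$. Let $0\to Q_1\to Q_0\to G\to0$ be a projective resolution over $\LL$. We have $(Q_0)_F\cong(Q_1)_F$, so $Q_0\cong Q_1$ by \eqref{eq:K0}. Reduction modulo $t$ gives an exact sequence
\[
0\to G\to\ov Q_1\to\ov Q_0\to G\to0.
\]
Hence $G$ has a $2$-periodic projective resolution over $\ov\LL$ in which all terms are isomorphic. It follows that $\Ext^1_{\ov\LL}(G,G)$ and $\Ext^2_{\ov\LL}(G,G)$ have the same dimension. So the latter vanishes, and $G\to\ov Q_1$ splits.
\end{proof}

\subsection{Loops}
Let $[\LL,\LL]$ be the span of all commutators. Suppose that $\LL$ has finite global dimension. Then each endomorphism of a finitely generated $\LL$-module has a Hattori-Stallings trace in $\LL/[\LL,\LL]$, defined by means of a finite projective resolution, see \cite{Le,I}. The trace is additive on short exact sequences, and it commutes with the passage to $\LL_F$. Right multiplication by $x$ on $\LL$ has trace $x$. Filtering $\LL$ by the $\LL x^m$, one obtains Lenzing's theorem: all nilpotent elements of $\LL$ lie in $[\LL,\LL]$.

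\begin{Prop}\label{prop:dvr}
Let $\LL$ be balanced, and put $A_j:=\LL/\LL(1-e_j)\LL$. Assume that $(A_j)_F\ne0$ for all $j$. The following hold:
\begin{itemize}
\item[(i)] The algebra $e_j\LL_Fe_j$ is local, and its residue algebra is a field $F_j$.
\item[(ii)] $A_j$ is isomorphic to the integral closure $\cO_j\cong K[[\vep]]$ of $R$ in $F_j$.
\item[(iii)] $e_j\LL e_k\LL e_j\subseteq[\LL,\LL]$ for $j\ne k$.
\end{itemize}
\end{Prop}

\begin{proof}
Each $(A_j)_F$ has a simple module, which is annihilated by all $e_l$ with $l\ne j$. These $r$ modules exhaust the simple $\LL_F$-modules. So $\LL_Fe_j$ is a direct sum of copies of one indecomposable projective module, and by \eqref{eq:K0} there is only one copy. Since $K$ is algebraically closed, all finite-dimensional division algebras over $F$ are commutative \cite[Chapter~X, \S7]{S}. This proves (i), and we have $\LL_F/\rad\LL_F=\prod_jF_j$.

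The image of $\LL$ in $\prod_jF_j$ lies in $\prod_j\cO_j$. We claim that it equals this ring. Let $y\in\prod_j\cO_j$, and let $x\in\LL_F$ be a preimage of $y$. The radical of $\LL_F$ is nilpotent, so $x$ is integral over $R$. Thus $X=\sum_{m\ge0}\LL x^m$ is a finitely generated $\LL$-module with $X_F=\LL_F$. Let $x'\in\LL$ represent the trace of right multiplication by $x$ on $X$. Then $x'\equiv x$ modulo $[\LL_F,\LL_F]$. Hence $x'$ maps to $y$, as claimed.

The kernel of $\LL\to\prod_j\cO_j$ is nilpotent. By Lenzing's theorem it lies in $[\LL,\LL]$, and this proves (iii). It follows that the kernel of the surjection $A_j\to\cO_j$ lies in $[A_j,A_j]\subseteq(\rad A_j)^2$. So $\rad A_j/(\rad A_j)^2$ is one-dimensional, and the complete local algebra $A_j$ is a quotient of a power series ring in one variable. In particular it is commutative, and the kernel is zero.
\end{proof}

\subsection{Two-cycles}

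\begin{Prop}\label{prop:2cycle}
Let $\LL$ be as in Proposition~\ref{prop:dvr}, and let $j\ne k$. Assume that $\Tor_2^\LL(S_j,S_j)=0$ and $\Tor_2^\LL(S_k,S_k)=0$. Then $e_j(\m/\m^2)e_k=0$ or $e_k(\m/\m^2)e_j=0$.
\end{Prop}

\begin{proof}
Choose elements of the spaces $e_l\m e_{l'}$ which give a basis of $\m/\m^2$, and call them arrows. Then $\LL/\m^3$ is spanned over $K$ by the paths of length at most $2$. The group $\Tor_2^\LL(S_l,S_l)$ is the kernel of $e_l\m\otimes_\LL\m e_l\to e_l\m^2e_l$. So for $l\in\{j,k\}$ the closed paths of length at most $2$ at $l$ form a basis of $e_l(\LL/\m^3)e_l$.

Suppose there are arrows $x\in e_j\m e_k$ and $y\in e_k\m e_j$. Then there is a $K$-linear form $\tau$ on $\LL/\m^3$ which takes the value $1$ on the paths $xy$ and $yx$, and the value $0$ on all other paths. It satisfies $\tau(pq)=\tau(qp)$ for all paths $p$ and $q$. Hence it vanishes on $[\LL,\LL]$. This contradicts Proposition~\ref{prop:dvr}(iii).
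\end{proof}

\section{Rigid modules and their lifts}\label{sec5}

Write $V=V_\bi$ and $\LL_0=\End(\wh V)$. This order is balanced by Proposition~\ref{prop:initial}, and $\ov\LL_0=\End(V)$. Since $\Pi_w\in\add(V)$, the functor $\Hom(V,-)$ is fully faithful on $\cC_w$.

\begin{Thm}\label{thm:present}
For each rigid $X\in\cC_w$ there is an exact sequence
\[
0\to V^1\to V^0\to X\to0
\]
with $V^0,V^1\in\add(V)$. The module $X$ has a unique lift, and it is $E$-filtered.
\end{Thm}

\begin{proof}
Put $X_0=X$, and form exact sequences $0\to X_{m+1}\to V^m\to X_m\to0$ by right $\add(V)$-approximations. By Lemma~\ref{lem:approx}, all $X_m$ are rigid and $\Ext^1(X_m,V)=0$ for $m\ge1$. The module $G_m=\Hom(V,X_m)$ is an $m$th syzygy over $\ov\LL_0$. Its first self-extension group is the cokernel of
\[
\Hom(V^m,X_m)\to\Hom(X_{m+1},X_m),
\]
which vanishes because $X_m$ is rigid. By Lemma~\ref{lem:period} we get $X_m\in\add(V)$ for large $m$. If $X_{m+1}\in\add(V)$ and $m\ge1$, then the $m$th sequence splits, so $X_m\in\add(V)$. Hence $X_1\in\add(V)$, which gives the required sequence.

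The map $V^1\to V^0$ lifts by Lemma~\ref{lem:lift}(i), and the cokernel $\wh X$ of the lifted map is a lift of $X$. It is unique by Lemma~\ref{lem:lift}(iii). The composition factors of $\wh X_F$ are among those of $\wh V_F$, so they are of the form $(\wh E_i)_F$. Intersect a composition series of $\wh X_F$ with $\wh X$. The factors are torsion free of rank one over some $K[[\vep_i]]$, hence isomorphic to $\wh E_i$. Reducing modulo $t$ we see that $X$ is $E$-filtered.
\end{proof}

\begin{Prop}\label{prop:tilt}
A basic rigid module $T\in\cC_w$ has at most $r$ indecomposable summands, with equality if and only if it is maximal rigid. In that case $\Hom(V,T)$ is a tilting $\ov\LL_0$-module, and $\End(\wh T)$ is balanced.
\end{Prop}

\begin{proof}
Take the sequence of Theorem~\ref{thm:present} for $X=T$ together with its lift. Both remain exact under $\Hom(V,-)$ and $\Hom(\wh V,-)$, respectively. So $G=\Hom(V,T)$ and $\wh G=\Hom(\wh V,\wh T)$ have projective dimension at most $1$. From these resolutions we see that they have no self-extensions, and that their endomorphism algebras are $\End(T)$ and $\End(\wh T)$. Thus $G$ is a partial tilting module, and it has at most $r$ summands \cite{B}. If it has $r$ summands, then $T$ is maximal rigid.

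Conversely, let $T$ be maximal rigid. Then $\Pi_w\in\add(T)$. By Lemma~\ref{lem:approx} and maximality, there is an exact sequence $0\to V\to T^0\to T^1\to0$ with $T^0,T^1\in\add(T)$. The first map lifts to $\wh V\to\wh T^0$, because it is the reduction of such a map: the sequence of Theorem~\ref{thm:present} for $T^0$ and its lift show that $\Hom(V,T^0)$ is the reduction of $\Hom(\wh V,\wh T^0)$. The cokernel of the lifted map is $\wh T^1$ by uniqueness of lifts. Applying $\Hom(V,-)$ and $\Hom(\wh V,-)$ shows that $G$ and $\wh G$ are tilting modules. In particular $T$ has $r$ summands. Also $\wh G_F$ is a tilting module over $(\LL_0)_F$. Tilting preserves finiteness of the global dimension and the number of simple modules \cite{Mi}. So $\End(\wh T)$ is balanced.
\end{proof}

This proves Theorem~\ref{thm:main1}(i) and (ii).

\section{Mutation}\label{sec6}

Let $T=T_1\oplus\cdots\oplus T_r$ be basic and maximal rigid in $\cC_w$. Put $\LL=\End(\wh T)$, let $e_j\in\LL$ be the idempotent belonging to $\wh T_j$, and let $A_j=\LL/\LL(1-e_j)\LL$. We call an index $k$ \emph{mutable} if $T_k\notin\add(\Pi_w)$.

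\subsection{Exchange sequences}\label{sec:6.1}
Let $k$ be mutable, and put $\ov T=T/T_k$. By Lemma~\ref{lem:approx}, a minimal left $\add(\ov T)$-approximation gives an exact sequence $0\to T_k\to T'\to Y\to0$ with $\ov T\oplus Y$ rigid. It does not split, so $Y\notin\add(T)$. The map $T'\to Y$ is a minimal right $\add(\ov T)$-approximation, and $T_k$ is indecomposable. Hence $Y$ is indecomposable. Dually we get $0\to Y'\to T''\to T_k\to0$ with $Y'$ indecomposable, $Y'\notin\add(T)$ and $\ov T\oplus Y'$ rigid.

An almost complete tilting module has at most two complements \cite{RS,HU}. Apply this to $\Hom(V,\ov T)$. By Proposition~\ref{prop:tilt} we get $Y\cong Y'=:T_k^*$, as well as the uniqueness of $T_k^*$. So we have the sequences \eqref{eq:exchange}.

Both approximations lift, and by uniqueness of lifts we obtain exact sequences
\begin{equation}\label{eq:exchangehat}
0\to\wh T_k\to\wh T'\to\wh T_k^*\to0,\qquad0\to\wh T_k^*\to\wh T''\to\wh T_k\to0.
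\end{equation}
Applying $\Hom(\wh T,-)$ gives a projective resolution of right $\LL$-modules
\begin{equation}\label{eq:resol}
0\to e_k\LL\to\Hom(\wh T,\wh T')\to\Hom(\wh T,\wh T'')\to e_k\LL\to A_k\to0.
\end{equation}
Its reduction modulo $t$ is the analogous complex built from \eqref{eq:exchange}, which is exact for the same reason. Therefore $A_k$ is free over $R$, and $(A_k)_F\ne0$. Dually, $\Hom(-,\wh T)$ gives a resolution of $A_k$ as a left module, with $T'$ and $T''$ interchanged. We also obtain
\begin{equation}\label{eq:extA}
\Ext^1(\wh T_k^*,\wh T_k)\cong A_k\cong\Ext^1(\wh T_k,\wh T_k^*)
\end{equation}
as left and right $\End(\wh T_k)$-modules, respectively. In the same way $\Ext^1(T_k^*,T_k)\cong A_k/tA_k$.

\subsection{Making all summands mutable}\label{sec:6.2}
Enlarge $C$ by a vertex $0$ with $c_0=1$, $c_{i0}=-2$ and $c_{0i}=-2c_i$ for all $i$. The $\Pi$-modules are the modules over the new algebra which vanish at the vertex $0$, and $\Pi_w$ is unchanged. The new Weyl group is the free product of $W$ and $\{1,s_0\}$. So
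\[
(i_1,\ldots,i_r,0,1,0,2,\ldots,0,n)
\]
is a reduced word for some element $w^+$. By Section~\ref{sec:3.3} the module
\[
T^+:=T\oplus V_{r+1}\oplus\cdots\oplus V_{r+2n}
\]
is basic and rigid in $\cC_{w^+}$. By Proposition~\ref{prop:tilt} it is maximal rigid. All indices $j\le r$ are mutable for $T^+$.

If $k$ is mutable for $T$, then $T_k^*\in\cC_w$ has no extensions with $V_{r+1},\ldots,V_{r+2n}$. So \eqref{eq:exchange} are also the exchange sequences of $T^+$ at $k$.

\begin{proof}[Proof of Theorem~\ref{thm:main1}(iii) and Theorem~\ref{thm:main2}(i)]
The algebra $A_j$ maps onto the corresponding algebra for $T^+$. By Section~\ref{sec:6.1} we get $(A_j)_F\ne0$ for all $j$. Now Proposition~\ref{prop:dvr} shows that $A_j\cong\cO_j$, where $F_j$ is the residue field of the local algebra $\End(\wh T_j)_F$. Thus $A_j/tA_j\cong K[\vep]/(\vep^{d_j})$ with $d_j=[F_j:F]$. This number depends only on $T_j$. The remaining statements were proved in Proposition~\ref{prop:tilt} and Section~\ref{sec:6.1}.
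\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(ii)]
Suppose that $T_j$ is a summand of $T'$ and of $T''$. Replacing $T$ by $T^+$ we may assume that $j$ and $k$ are both mutable. The two middle projective modules in \eqref{eq:resol} have no summand $e_k\LL$. Hence $\Tor_1^\LL(A_k,S_k)=0=\Tor_2^\LL(A_k,S_k)$. Since $A_k\cong K[[\vep]]$, there is an exact sequence $0\to A_k\to A_k\to S_k\to0$. It follows that $\Tor_2^\LL(S_k,S_k)=0$. The same holds for $j$.

Let $J=e_k\LL(1-e_k)\LL$. Its projective cover is $\Hom(\wh T,\wh T'')$, so $Je_j\ne J\m e_j$. If we had $e_k\m e_j=e_k\m^2e_j$, then
\[
Je_j=J\m e_j+(e_k\m e_k)Je_j,
\]
which is impossible by Nakayama's lemma. Thus $e_k(\m/\m^2)e_j\ne0$. Dually, $e_j(\m/\m^2)e_k\ne0$ because $T_j$ is a summand of $T'$. This contradicts Proposition~\ref{prop:2cycle}.
\end{proof}

\subsection{Exchange matrices}
Let $h_T=(\dim\Hom(T_j,T_l))_{j,l}$. Its entries are the numbers $\dim_Fe_l\LL_Fe_j$, and $\LL_F$ is basic of finite global dimension. So $h_T$ is invertible over $\mathbb Q$. Let $\wti D$ be the matrix of the same shape as $\wti B_T$ with entries $\delta_{jk}d_k$. Counting dimensions in the reductions of \eqref{eq:resol} and of its left-hand version gives
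\begin{equation}\label{eq:hB}
h_T\wti B_T=\wti D,\qquad h_T^{\top}\wti B_T=-\wti D.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(iii)]
By \eqref{eq:hB} we have $\wti B_T^\top\wti D=\wti B_T^\top h_T\wti B_T=-\wti D^\top\wti B_T$. This says that $d_jb_{jk}=-d_kb_{kj}$.

Write $[x]_+=\max(x,0)$. Let $\mathsf E$ be the identity matrix with its $k$th column replaced by $\mathsf E_{kk}=-1$ and $\mathsf E_{jk}=[b_{jk}]_+$. Let $\mathsf F$ be the identity matrix on the mutable indices with its $k$th row replaced by $\mathsf F_{kk}=-1$ and $\mathsf F_{kj}=[-b_{kj}]_+$. Then $\mathsf E^2=1$, and $\mu_k(\wti B_T)=\mathsf E\wti B_T\mathsf F$, see \cite{BZ}. Skew-symmetrizability gives $\mathsf E^\top\wti D\mathsf F=\wti D$.

By (ii) we have $T'\cong\bigoplus_jT_j^{[b_{jk}]_+}$. For $j\ne k$ the functors $\Hom(T_j,-)$ and $\Hom(-,T_j)$ are exact on the first sequence in \eqref{eq:exchange}. The functors $\Hom(T_k^*,-)$ and $\Hom(-,T_k)$ give
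\begin{align*}
\dim\Hom(T_k^*,T_k^*)&=\dim\Hom(T_k^*,T')-\dim\Hom(T_k^*,T_k)+d_k,\\
\dim\Hom(T_k^*,T_k)&=\dim\Hom(T',T_k)-\dim\Hom(T_k,T_k)+d_k.
\end{align*}
Altogether we get $h_{\mu_k(T)}=\mathsf E^\top h_T\mathsf E$, and hence $h_{\mu_k(T)}\,\mu_k(\wti B_T)=\wti D$.

The matrix $\wti D$ is the same for $T$ and for $\mu_k(T)$. For $j\ne k$ this holds because $d_j$ depends only on $T_j$. For $j=k$ it holds because $\Ext^1(T_k^*,T_k)$ and $\Ext^1(T_k,T_k^*)$ have the same dimension. Now \eqref{eq:hB} for $\mu_k(T)$ and the invertibility of $h_{\mu_k(T)}$ finish the proof.
\end{proof}

The proof also shows that $\wti B_T$ and $h_T^\top-h_T$ form a compatible pair in the sense of \cite{BZ}, and that this pair mutates according to the rule for quantum seeds.

\begin{proof}[Proof of Theorem~\ref{thm:main2}(iv)]
Let $T=V_\bi$. We have $d_k=c_{i_k}$ by Proposition~\ref{prop:initial}. So it suffices to check that $h_T\wti B_\bi=\wti D$.

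View $h=h_T$ as a bilinear form on $\Z^r$ with standard basis $\be_k$. Put $\be_0=0$ and $\bm_k=\be_k-\be_{k^-}$. By \eqref{eq:layer} and \eqref{eq:orth} we have $h(\bm_p,\bm_l)=0$ for $l<p$. By \eqref{eq:CB} we have $h(\bm_p,\bm_l)+h(\bm_l,\bm_p)=(\beta_p,\beta_l)$. Hence $h(\bm_p,\bm_p)=c_{i_p}$, and $h(\bm_p,\bm_l)=(\beta_p,\beta_l)$ for $p<l$.

Let $k^+\le r$ and $i=i_k$. The $k$th column of $\wti B_\bi$ is $-\mathbf x$, where
\[
\mathbf x=\bm_k+\bm_{k^+}+\sum_{k<l<k^+}c_{i_li}\bm_l.
\]
From $w_l(\alpha_i)=w_{l-1}(\alpha_i)-c_{i_li}\beta_l$ we get
\[
\beta_{k^+}+\sum_{p<l<k^+}c_{i_li}\beta_l=w_p(\alpha_i)\qquad(k\le p<k^+).
\]
Note also that $\beta_p=-w_p(\alpha_{i_p})$. It follows that $h(\bm_p,\mathbf x)$ equals $-c_i$ for $p=k$, equals $c_i$ for $p=k^+$, and vanishes for all other $p$. Since $\be_q$ is the sum of the $\bm_p$ with $p\le q$ and $i_p=i_q$, we obtain $h(\be_q,-\mathbf x)=c_i\delta_{qk}$.
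\end{proof}

\section{Cluster monomials and the dual semicanonical basis}\label{sec7}

In this section $K=\C$.

\subsection{Fei's basis}\label{sec:7.1}
Let $\sigma$ be a topological generator of $\operatorname{Gal}(\ov F/F)\cong\wh\Z$. For an $F$-variety $Y$, let $\chi_\sigma(Y)$ be the alternating sum of the traces of $\sigma$ on the compactly supported $\ell$-adic cohomology groups of $Y_{\ov F}$. This invariant is additive for stratifications and multiplicative for products, and $\chi_\sigma(\mathbb A^m)=1$. It vanishes if $Y_{\ov F}$ is a finite disjoint union of locally closed pieces which $\sigma$ permutes without fixing any of them.

A finite-dimensional $\wh\Pi_F$-module $M$ is \emph{nilpotent} if its composition factors are among the $(\wh E_i)_F$. For a word $\bj=(j_1,\ldots,j_m)$ let $\Fl_\bj(M)$ be the projective $F$-variety whose geometric points are the chains of submodules
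\[
0=M^0\subset M^1\subset\cdots\subset M^m=\ov F\otimes_FM\qquad\text{with}\qquad M^s/M^{s-1}\cong\ov F\otimes_R\wh E_{j_s}.
\]
Let $\theta_i$ be the Chevalley generators of $\n$, and put $\theta_\bj=\theta_{j_1}\cdots\theta_{j_m}$.

Gei{\ss}, Leclerc and Schr\"oer \cite[Theorem~1.1]{GLS5} proved that each component of the variety of $E$-filtered modules with rank vector $\beta$ has dimension at most $\dim G-(\beta,\beta)/2$. Here $G$ is the base change group. A component is \emph{maximal} if equality holds. We use the following statements, which are contained in the first two main theorems of \cite{F2}.
\begin{itemize}
\item[(F1)] For nilpotent $M$, the formula $\vph_M(\theta_\bj)=\chi_\sigma(\Fl_\bj(M))$ defines an element $\vph_M$ of $\C[N]$. We have $\vph_{M\oplus M'}=\vph_M\vph_{M'}$.
\item[(F2)] For each maximal component $Z$ let $\rho_Z$ be Fei's generic functional. It is the function $\vph$ of the generic fibre of a lattice over $\Bbbk[[t]]$ whose reduction is a generic point of $Z$. Here $\Bbbk\supseteq\C$ is algebraically closed, and $\chi_\sigma$ is invariant under this extension of coefficients. The $\rho_Z$ form a basis of $\C[N]$.
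\end{itemize}
For symmetric $C$ this basis is dual to Lusztig's semicanonical basis \cite{F2}.

\begin{proof}[Proof of Theorem~\ref{thm:main3}(i)]
The module $X$ is $E$-filtered by Theorem~\ref{thm:present}. By \eqref{eq:CB} we have $\dim\End(X)=(\rk X,\rk X)/2$. So the orbit of $X$ is dense in a maximal component $Z$. The lattice in (F2) is then a lift of the rigid module $\Bbbk\otimes_\C X$. By Lemma~\ref{lem:lift}(iii) over $\Bbbk$, it is isomorphic to $\Bbbk[[t]]\otimes_R\wh X$. Hence $\rho_Z=\vph_X$.
\end{proof}

\subsection{The exchange relation}
The proof of the next proposition adapts the method of \cite{GLS2} to $\chi_\sigma$.

\begin{Prop}\label{prop:mult}
Let $M$ and $N$ be nilpotent. Assume that $\End(N)$ contains a field $F'\supseteq F$ over which $\Ext^1(M,N)$ and $\Ext^1(N,M)$ are one-dimensional. Let
\[
0\to N\to Y\to M\to0\qquad\text{and}\qquad0\to M\to Y'\to N\to0
\]
be non-split exact sequences. Then $\vph_M\vph_N=\vph_Y+\vph_{Y'}$.
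\end{Prop}

\begin{proof}
Let $d=[F':F]$, and fix a word $\bj$. Let $\bbP$ be the projective space of $\Ext^1(M,N)$ over $F$. Let $\cW\to\bbP$ be the variety of flags of type $\bj$ in the middle terms of the universal extension. We compute $\chi_\sigma(\cW)$ in two ways.

Over $\ov F$, the space $\bbP$ has one coordinate for each embedding of $F'$, and $\sigma$ permutes these coordinates cyclically. So the open torus is the only $\sigma$-stable coordinate stratum, and its $\chi_\sigma$ equals $\chi_\sigma(\bbP)=d$. This torus is the quotient of $\operatorname{Res}_{F'/F}\mathbb G_m$ by $\mathbb G_m$, and the quotient map has Zariski local sections. The group $\operatorname{Res}_{F'/F}\mathbb G_m$ acts on $N$ by automorphisms. Hence $\cW$ is Zariski locally trivial over the torus, with fibre $\Fl_\bj(Y)$. We get
\[
\chi_\sigma(\cW)=d\,\vph_Y(\theta_\bj).
\]

On the other hand, a flag in a middle term induces filtrations $(N^s)$ of $N$ and $(M^s)$ of $M$. Each factor $\ov F\otimes\wh E_{j_s}$ is a sum of $c_{j_s}$ distinct simple modules, which $\sigma$ permutes cyclically. These are distributed between $N^s/N^{s-1}$ and $M^s/M^{s-1}$. Only the $\sigma$-stable distributions contribute to $\chi_\sigma$. So we may assume that each factor goes entirely to $M$ or entirely to $N$. Such pairs of filtrations form a variety $\Phi$. It is the disjoint union of the products $\Fl_{\bj'}(M)\times\Fl_{\bj''}(N)$ over all ways of writing $\bj$ as a shuffle of two words $\bj'$ and $\bj''$. Thus $\chi_\sigma(\Phi)=(\vph_M\vph_N)(\theta_\bj)$.

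Let $\phi$ be a point of $\Phi$, and extend scalars to its residue field. Let $\sC_\phi^\bullet\subseteq\sC^\bullet(M,N)$ be the subcomplex of maps sending $M^s$ to $N^s$ for all $s$. Let $L_\phi$ be the image of $\rH^1(\sC_\phi^\bullet)$ in $\Ext^1(M,N)$. For the extension given by a cocycle $x$, the flags inducing $\phi$ are parametrized by
\[
\{f\in\sC^0(M,N)/\sC^0_\phi\mid x+d^0(f)\in\sC^1_\phi\}.
\]
This is an affine space if the class of $x$ lies in $L_\phi$, and it is empty otherwise. Stratify $\Phi$ so that $L_\phi$ is a vector bundle on each stratum. Then
\[
d\,\vph_Y(\theta_\bj)=\sum_{m\ge0}m\,\chi_\sigma(\{\phi\in\Phi\mid\dim L_\phi=m\}).
\]
The same formula holds for $Y'$, with the analogous subspaces $L'_\phi\subseteq\Ext^1(N,M)$.

Under the pairing of Lemma~\ref{lem:dual}, the annihilator of $\sC_\phi^\bullet$ consists of the maps sending $N^s$ to $M^{s-1}$ for all $s$. For each $s$ we have $N^s=N^{s-1}$ or $M^s=M^{s-1}$. So these are exactly the maps sending $N^s$ to $M^s$ for all $s$. Now $L_\phi$ is the kernel of $\Ext^1(M,N)\to\rH^1(\sC^\bullet(M,N)/\sC_\phi^\bullet)$, and hence it is the annihilator of $L'_\phi$. Therefore $\dim L_\phi+\dim L'_\phi=d$. Adding the two formulas and dividing by $d$ gives the result.
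\end{proof}

\subsection{The initial cluster}\label{sec:7.3}
Fix $k$ and put $i=i_k$. The integrable lowest weight module with lowest weight $-\vpi_i$ is
\[
U(\n)\Big/\sum_jU(\n)\theta_j^{1+\delta_{ij}},
\]
see \cite[Corollary~10.4]{K}. Its weight space of weight $-w_k\vpi_i$ is one-dimensional. It is spanned by the class of
\[
\theta=\frac{\theta_{i_1}^{a_1}}{a_1!}\cdots\frac{\theta_{i_k}^{a_k}}{a_k!},\qquad\text{where }a_s=(s_{i_{s+1}}\cdots s_{i_k}\vpi_i,\alpha_{i_s})/c_{i_s}.
\]
The \emph{unipotent minor} $\Delta_k\in\C[N]$ is the linear form on $U(\n)$ which factors through this module, vanishes on its other weight spaces, and satisfies $\Delta_k(\theta)=1$.

\begin{Lem}\label{lem:minor}
We have $\vph_{V_k}=\Delta_k$.
\end{Lem}

\begin{proof}
The lattice $\wh V_k$ is generated by one element of $e_i\wh V_k$. Hence $\Fl_\bj((\wh V_k)_F)$ is empty if $\bj$ ends with a letter $j\ne i$ or with $(i,i)$. So $\vph_{V_k}$ factors through the lowest weight module. It is supported in degree $\rk V_k=\vpi_i-w_k\vpi_i$.

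Put $U_s=I_{i_{s+1}}\cdots I_{i_k}V_k$. By Proposition~\ref{prop:ideal}(iii), the largest factor module of $U_s$ supported at $i_s$ is $U_s/U_{s-1}\cong E_{i_s}^{a_s}$. By the construction of $\wh V_k$, this filtration lifts to a filtration $(\wh U_s)$ with factors $\wh E_{i_s}^{a_s}$. By Nakayama's lemma, $\wh U_s/\wh U_{s-1}$ is again the largest factor module of $\wh U_s$ supported at $i_s$. By descending induction on $s$, every flag of type $(i_1^{a_1},\ldots,i_k^{a_k})$ therefore refines the filtration $(\ov F\otimes\wh U_s)$.

So the variety of these flags is the product over $s$ of the Weil restrictions, from $\C((\vep_{i_s}))$ to $F$, of the varieties of complete flags in dimension $a_s$. On the cohomology of the $s$th factor, $\sigma$ cyclically permutes $c_{i_s}$ tensor factors. Each of them has dimension $a_s!$ and lies in even degrees, so the trace is $a_s!$. Hence $\vph_{V_k}(\theta)=1$.
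\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}(ii) and (iii)]
The first statement of (ii) is Lemma~\ref{lem:minor}. The residue field $F_k$ of the local algebra $\End(\wh T_k)_F$ is separable over $F$, so it lifts to a subfield. By \eqref{eq:extA}, both extension groups between $(\wh T_k)_F$ and $(\wh T_k^*)_F$ are one-dimensional over this subfield, and they are generated by the classes of \eqref{eq:exchangehat}. So Proposition~\ref{prop:mult} gives the second statement of (ii).

Non-isomorphic rigid modules have different orbit closures. By (i) and (F2), their functions are distinct elements of a basis. By (F1) and Theorem~\ref{thm:main2}(ii), the relation in (ii) reads
\[
\vph_{T_k}\vph_{T_k^*}=\prod_j\vph_{T_j}^{[b_{jk}]_+}+\prod_j\vph_{T_j}^{[-b_{jk}]_+}.
\]
Theorem~\ref{thm:main2}(iii),(iv) and induction now show that the pairs $((\vph_{T_1},\ldots,\vph_{T_r}),\wti B_T)$, with $T$ obtained from $V_\bi$ by mutations, are exactly the seeds of $\mathcal A(w)$. This proves (iii).
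\end{proof}

\section{An example}\label{sec8}

Let
\[
C=\begin{pmatrix}2&-1\\-2&2\end{pmatrix},\qquad D=\operatorname{diag}(2,1),\qquad\bi=(1,2,1,2).
\]
This is the Dynkin type $B_2$ considered in \cite[Section~13]{GLS4}, and $\bi$ is a reduced word for $w_0$. We have $V_1=E_1$, $V_3=\Pi e_1$ and $V_4=\Pi e_2$. The module $V_2$ is uniserial with composition factors $2,1,1$, read from the top. The rank vectors of $V_1,\ldots,V_4$ are $(1,0)$, $(1,1)$, $(2,2)$ and $(1,2)$, and
\[
\wti B_\bi=\begin{pmatrix}0&-1\\2&0\\-1&1\\0&-1\end{pmatrix}.
\]
The exchange sequences are
\begin{align*}
&0\to V_1\to V_2\oplus V_2\to V_1^*\to0,&&0\to V_1^*\to V_3\to V_1\to0,\\
&0\to V_2\to V_3\to V_2^*\to0,&&0\to V_2^*\to V_1\oplus V_4\to V_2\to0.
\end{align*}
Thus $\Delta_1\vph_{V_1^*}=\Delta_2^2+\Delta_3$ and $\Delta_2\vph_{V_2^*}=\Delta_3+\Delta_1\Delta_4$.

The space $\Ext^1(V_1^*,V_1)$ has dimension $d_1=2$, and the quiver of $\End(V_\bi)$ has a loop at $V_1$. So $\End(V_\bi)$ has infinite global dimension \cite{I}. In the order $\End(\wh V)$ this loop generates the discrete valuation ring $A_1=K[[\vep_1]]$, and the global dimension is finite.

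\begin{thebibliography}{GLS6}

\bibitem[BZ]{BZ} A.~Berenstein, A.~Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. 195 (2005), 405--455.

\bibitem[B]{B} K.~Bongartz, \emph{Tilted algebras}, Lecture Notes in Math. 903, Springer, 1981, 26--38.

\bibitem[BIRS]{BIRS} A.~Buan, O.~Iyama, I.~Reiten, J.~Scott, \emph{Cluster structures for 2-Calabi-Yau categories and unipotent groups}, Compos. Math. 145 (2009), 1035--1079.

\bibitem[BMV]{BMV} A.~Buan, R.~Marsh, D.~Vatne, \emph{Cluster structures from 2-Calabi-Yau categories with loops}, Math. Z. 265 (2010), 951--970.

\bibitem[D]{D} L.~Demonet, \emph{Categorification of skew-symmetrizable cluster algebras}, Algebr. Represent. Theory 14 (2011), 1087--1162.

\bibitem[E]{E} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980), 35--64.

\bibitem[F1]{F1} J.~Fei, \emph{Ramified quivers with potentials, monodromy characters, and cluster bases I}, arXiv:2610.09868.

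\bibitem[F2]{F2} J.~Fei, \emph{Ramified convolution and monodromy bases for symmetrizable Kac-Moody algebras}, arXiv:2610.29051.

\bibitem[FG]{FG} C.~Fu, S.~Geng, \emph{Tilting modules and support $\tau$-tilting modules over preprojective algebras associated with symmetrizable Cartan matrices}, Algebr. Represent. Theory 22 (2019), 1239--1260.

\bibitem[G]{G} C.~Gei{\ss}, \emph{Quivers with relations for symmetrizable Cartan matrices and algebraic Lie theory}, Proc. ICM 2018, arXiv:1803.11398.

\bibitem[GLS1]{GLS1} C.~Gei{\ss}, B.~Leclerc, J.~Schr\"oer, \emph{Rigid modules over preprojective algebras}, Invent. Math. 165 (2006), 589--632.

\bibitem[GLS2]{GLS2} C.~Gei{\ss}, B.~Leclerc, J.~Schr\"oer, \emph{Semicanonical bases and preprojective algebras II: A multiplication formula}, Compos. Math. 143 (2007), 1313--1334.

\bibitem[GLS3]{GLS3} C.~Gei{\ss}, B.~Leclerc, J.~Schr\"oer, \emph{Kac-Moody groups and cluster algebras}, Adv. Math. 228 (2011), 329--433.

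\bibitem[GLS4]{GLS4} C.~Gei{\ss}, B.~Leclerc, J.~Schr\"oer, \emph{Quivers with relations for symmetrizable Cartan matrices I: Foundations}, Invent. Math. 209 (2017), 61--158.

\bibitem[GLS5]{GLS5} C.~Gei{\ss}, B.~Leclerc, J.~Schr\"oer, \emph{Quivers with relations for symmetrizable Cartan matrices IV: Crystal graphs and semicanonical functions}, Selecta Math. 24 (2018), 3283--3348.

\bibitem[GLS6]{GLS6} C.~Gei{\ss}, B.~Leclerc, J.~Schr\"oer, \emph{Rigid modules and Schur roots}, Math. Z. 295 (2020), 1245--1277.

\bibitem[GY]{GY} K.~Goodearl, M.~Yakimov, \emph{Integral quantum cluster structures}, Duke Math. J. 170 (2021), 1137--1200.

\bibitem[HU]{HU} D.~Happel, L.~Unger, \emph{Almost complete tilting modules}, Proc. Amer. Math. Soc. 107 (1989), 603--610.

\bibitem[I]{I} K.~Igusa, \emph{Notes on the no loops conjecture}, J. Pure Appl. Algebra 69 (1990), 161--176.

\bibitem[K]{K} V.~Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

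\bibitem[Le]{Le} H.~Lenzing, \emph{Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. 108 (1969), 313--324.

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Semicanonical bases arising from enveloping algebras}, Adv. Math. 151 (2000), 129--139.

\bibitem[Mi]{Mi} Y.~Miyashita, \emph{Tilting modules of finite projective dimension}, Math. Z. 193 (1986), 113--146.

\bibitem[Mu]{Mu} K.~Murakami, \emph{PBW parametrizations and generalized preprojective algebras}, Adv. Math. 395 (2022), 108144.

\bibitem[RS]{RS} C.~Riedtmann, A.~Schofield, \emph{On open orbits and their complements}, J. Algebra 130 (1990), 388--411.

\bibitem[S]{S} J.-P.~Serre, \emph{Local fields}, Graduate Texts in Math. 67, Springer, 1979.

\bibitem[ZZ]{ZZ} Y.~Zhou, B.~Zhu, \emph{Maximal rigid subcategories in 2-Calabi-Yau triangulated categories}, J. Algebra 348 (2011), 49--60.

\end{thebibliography}

\end{document}
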